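# The limit Calderón–Zygmund estimate for Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Lipschitz functions that solve $\partial_tu+H(Du)=0$ almost everywhere, with no viscosity or entropy condition, and for which one elliptic expression $\operatorname{div}a(Du)$ is a measure. We prove that all second derivatives are then measures, with a local estimate, provided $D^2H$ is non-negative and has rank at least $n-1$. For convex Hamiltonians this rank condition is also necessary. When $D^2H>0$ the gradient has no Cantor part. In particular, in every dimension, a solution of $|Du|=1$ has gradient in $SBV_{\rm loc}$ as soon as its Laplacian is a measure.

**Contents.** 1. Introduction and results. 2. Preliminaries, function spaces. 3. Estimates for classical solutions. 4. Basic approximation. 5. Comparison estimates. 6. The BV estimate. 7. The non-degenerate case. 8. Sharpness, extensions.

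## 1. Introduction and results

This paper deals with the pair of equations

$$
\begin{cases}\partial_tu+H(Du)=0\\ \operatorname{div}a(Du)=\mu\end{cases}\qquad\text{in }\Omega\subset\mathbb R\times\mathbb R^n. \tag{1.1}
$$

The set $\Omega$ is open, $D$ and $\operatorname{div}$ act on the space variables, and $\mu$ is a signed Radon measure. We always assume that $H\in C^2(\mathbb R^n)$, and that $a\in C^1(\mathbb R^n,\mathbb R^n)$ satisfies

$$
\nu|\eta|^2\le\langle Da(\xi)\eta,\eta\rangle,\qquad |Da(\xi)|\le L \tag{1.2}
$$

for all $\xi,\eta\in\mathbb R^n$, where $0<\nu\le L$. Solutions that do not depend on time are allowed, and the model case is

$$
|Du|=1,\qquad \Delta u=\mu. \tag{1.3}
$$

**Definition 1.** A solution of (1.1) is a locally Lipschitz function that satisfies the first equation almost everywhere and the second one in the sense of distributions.

Neither equation alone makes $Du$ a function of bounded variation. For the second one this is the failure of Calderón–Zygmund theory in $L^1$, a case of Ornstein's non-inequality [23]. For the Laplacian one retains approximate differentiability of $Du$ and weak type bounds [11, 1]. For non-linear operators Mingione [22] proved that $Du\in W^{1-\varepsilon,1}_{\rm loc}$ for every $\varepsilon\in(0,1)$; see also [5]. One cannot take $\varepsilon=0$.

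The first equation has a large supply of irregular solutions [13], and two ways of selecting better ones have been studied.

- Viscosity solutions are semiconcave when $D^2H>0$ [20]. Their gradients are in $SBV$ by the theorems of Ambrosio & De Lellis [2] and Bianchini & De Lellis & Robyr [6]; see also [7]. These proofs depend on the one-sided bound for the Hessian.
- Without a one-sided bound there is a structure theory based on entropies and Besov regularity [3, 15, 14, 19]. It is confined to two independent variables.

We ask *whether the two equations together restore the limit case of the Calderón–Zygmund theory*. We have not seen the question posed in this form, and we know of no answer for (1.3) in any dimension $n\ge3$. In the plane a positive answer is plausible on algebraic grounds, since the relations $D^2u\,Du=0$ and $\Delta u=\mu$ formally determine the Hessian. For $n\geq3$ they leave $n(n-1)/2-1$ components free. Likewise, the first equation in (1.1) puts no pointwise constraint on $D^2u$, because every smooth compactly supported function is the initial value of a classical solution.

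### 1.1. General Hamiltonians

We write $z=(t,x)$, denote by $D_z$ the full gradient, and let $Q_R=(t_0-R,t_0+R)\times B_R(x_0)$.

**Theorem 1.1 (Limit Calderón–Zygmund estimate).** *Let $K\subset\mathbb R^n$ be compact, and assume that*

$$
D^2H(\xi)\ge0,\qquad \operatorname{rank}D^2H(\xi)\ge n-1\qquad\text{for every }\xi\in K. \tag{1.4}
$$

*If $u$ solves (1.1) and $Du\in K$ almost everywhere, then $Du\in BV_{\rm loc}(\Omega,\mathbb R^n)$. Moreover, whenever $Q_{8R}\Subset\Omega$,*

$$
|D_zDu|(Q_R)\le c\,|\mu|(Q_{8R})+c\,R^n, \tag{1.5}
$$

*where $c\equiv c(n,H,a,K)$.*

No relation between $a$ and $H$ is required, and $\mu$ has no prescribed sign. In the convex class, (1.4) is the exact condition.

**Theorem 1.2 (Characterization).** *Let $H$ be convex. Every solution of (1.1), for every $\Omega$ and $\mu$, has gradient in $BV_{\rm loc}$ if and only if $\operatorname{rank}D^2H\ge n-1$ everywhere. If the rank condition fails at one point, there is a solution $u\in C^1$, with $\mu\in L^1$, such that $Du\notin BV_{\rm loc}$.*

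### 1.2. The non-degenerate case

When $D^2H$ is positive definite, we can also describe the singular part of the Hessian. We call *characteristic* an open segment along which $Du$ exists and equals a constant $p$, and whose velocity is $DH(p)$.

**Theorem 1.3 (SBV regularity).** *Assume that $D^2H>0$ on $\mathbb R^n$, and let $u$ solve (1.1). Then:*

*(i) $Du\in SBV_{\rm loc}(\Omega,\mathbb R^n)$.*

*(ii) The singular part $\mu^s$ is concentrated on the jump set of $Du$, and*

$$
\nu\,|D^sDu|\le|\mu^s|\le L\,|D^sDu|.
$$

*In particular, $\mu\in L^1_{\rm loc}$ implies $u\in W^{2,1}_{\rm loc}(\Omega)$.*

*(iii) Let $Q_{8R}\Subset\Omega$ and $\tau>0$. The points of $Q_R$ that are not midpoints of a characteristic of duration $2\tau$ form a set of measure at most*

$$
c\,\tau\,\big(|\mu|(Q_{8R})+R^n\big),\qquad c\equiv c\big(n,H,a,\|Du\|_{L^\infty(Q_{8R})}\big).
$$

The Laplacian of a semiconcave function is a measure. Part (i) therefore contains the space-time $SBV$ theorem of [6], and it shows that the viscosity condition plays no role there: *every almost everywhere solution with gradient in $BV$ has gradient in $SBV$.*

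### 1.3. Stationary problems

**Corollary 1.4 (Eikonal equations).** *Let $D^2H>0$, and let $u$ be a locally Lipschitz function on an open subset of $\mathbb R^n$ with $H(Du)=0$ almost everywhere. The following are equivalent:*

*(a) $\Delta u$ is a Radon measure;*

*(b) $\operatorname{div}a(Du)$ is a Radon measure for some $a$ satisfying (1.2);*

*(c) $Du\in BV_{\rm loc}$;*

*(d) $Du\in SBV_{\rm loc}$.*

*For solutions of (1.3), and balls $B_{8R}$ compactly contained in the domain,*

$$
|D^2u|(B_R)\le c(n)\big(|\Delta u|(B_{8R})+R^{n-1}\big).
$$

### 1.4. Techniques

We cut time into intervals of length $\tau$, and on each of them we compare $u$ with a classical solution $v$ satisfying $|D^2v|\le c/\tau$. The comparison estimate bounds the *measure of the set* $\{u\ne v\}$. It holds because the error made in linearizing $H$ is quadratic in $Du-Dv$, and this quantity is controlled near $\{u=v\}$ by the truncation estimate for the second equation. The truncation method is due to Boccardo & Gallouët [8]; we apply it to the difference of two functions, as in [22, Lemma 4.1].

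For classical solutions we use the bounded quantity

$$
\frac{\operatorname{div}a(Dv)}{\sqrt{1+|D^2v|^2}}.
$$

By the Riccati equation it decreases along characteristics at a rate comparable to $|D^2v|$, up to errors of size $1+|\operatorname{div}a(Dv)|$. Since it is bounded, replacing $v$ by $u$ costs only the measure of $\{u\neq v\}$. The resulting inequalities telescope in time and give (1.5).

Section 2 fixes notation and recalls standard facts. Section 3 treats classical solutions, Section 4 constructs their initial values, and Section 5 contains the comparison estimate. Theorem 1.1 is proved in Section 6, and Theorem 1.3 and Corollary 1.4 in Section 7. Section 8 contains the proof of Theorem 1.2 and further examples.

## 2. Preliminaries, function spaces

### 2.1. Notation and reductions

The letter $c$ stands for constants depending only on $n,H,a,K$. We put $M=\max_K|\xi|$ and

$$
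T_k(s)=\max\{-1,\min\{1,s/k\}\},\qquad k>0.
$$

The rescaling $u\mapsto R^{-1}u(z_0+R\,\cdot)$ preserves the form of (1.1). We may therefore work with $R=1$ and cylinders centered at the origin, with $u$ Lipschitz on $\overline{Q_8}$ and $|Du|\le M$.

We may also assume that $a(0)=0$. After multiplying $H$ by a cut-off function equal to one near $\overline{B_M}$, and enlarging $L$, we assume that

$$
|D^2H|\le L\quad\text{on }\mathbb R^n. \tag{2.1}
$$

### 2.2. Slices of the measure

Let $m(t)-1\in[0,\infty]$ be the total variation in $B_8$ of the distribution $\operatorname{div}a(Du(t,\cdot))$. Then

$$
\int_{-8}^8m(t)\,dt\le \mathfrak m:=16+|\mu|(Q_8). \tag{2.2}
$$

Indeed, if $\varphi\in C^1_c(B_8)$, $|\varphi|\le1$, and $I$ is an interval, then

$$
\Big|\int_I\int\langle a(Du),D\varphi\rangle\,dx\,dt\Big|\le|\mu|(I\times B_8).
$$

We differentiate this inequality in time and take the supremum over a countable dense family of functions $\varphi$.

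### 2.3. Sobolev and BV functions

We use the following truncation theorem; see [21] and [16, Proposition A.2].

**Lemma 2.1.** *For $w\in W^{2,2}(\mathbb R^n)$ and $\lambda>0$ there is $v\in W^{2,\infty}(\mathbb R^n)$ such that*

$$
\|v\|_{W^{2,\infty}}\le c(n)\lambda,\qquad |\{v\ne w\}|\le c(n)\lambda^{-2}\|w\|_{W^{2,2}}^2.
$$

Approximate differentials of two maps agree almost everywhere on the set where the maps agree. For the chain rule, slicing and approximate differentiability in $BV$ we refer to [4, Chapter 3]. We also need [4, Proposition 3.92], in the following form.

**Lemma 2.2.** *Let $f$ be a $BV$ map, $S_f$ its approximate discontinuity set, and $\tilde f$ its approximate limit outside $S_f$. The Cantor part of the derivative of $f$ vanishes on $S_f$ and on $\{\tilde f=0\}$.*

## 3. Estimates for classical solutions

Let $v_0\in C^1(\mathbb R^n)$ have a bounded Lipschitz gradient $p=Dv_0$, and assume that

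$$
\tau\operatorname{Lip}(DH\circ p)\le 1/2. \tag{3.1}
$$

For $|s|\le\tau$ the map $X_s(y)=y+sDH(p(y))$ is a bijection of $\mathbb R^n$, with $\operatorname{Lip}X_s\le3/2$ and $\operatorname{Lip}X_s^{-1}\le2$. Define

$$
v(t_0+s,X_s(y))=v_0(y)+s\big(\langle p(y),DH(p(y))\rangle-H(p(y))\big). \tag{3.2}
$$

Differentiation in $y$ and in $s$ gives

$$
Dv(t_0+s,X_s(y))=p(y),\qquad \partial_tv+H(Dv)=0. \tag{3.3}
$$

We call $v$ the *classical solution* with value $v_0$ at time $t_0$.

At a point $y$ where $p$ is differentiable, put $\mathsf H=D^2H(p(y))$, $A_s=D^2v(t_0+s,X_s(y))$ and $J_s=\det DX_s(y)>0$. Then $A_s=A_0(I+s\mathsf HA_0)^{-1}$, and therefore

$$
\frac{d}{ds}A_s=-A_s\mathsf HA_s,\qquad \frac d{ds}J_s=\operatorname{tr}(\mathsf HA_s)\,J_s. \tag{3.4}
$$

For $\xi\in\mathbb R^n$ and a symmetric matrix $A$ we write $\mathsf a=Da(\xi)$, $\mathsf H=D^2H(\xi)$ and $[A]=\sqrt{1+|A|^2}$, where $|A|^2=\operatorname{tr}A^2$. We define

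$$
\Phi(\xi,A)=\frac{\operatorname{tr}(\mathsf aA)}{[A]},
$$

$$
\mathcal R(\xi,A)=-\frac{\operatorname{tr}(\mathsf aA\mathsf HA)}{[A]}+\frac{\operatorname{tr}(\mathsf aA)}{[A]}\left(\frac{\operatorname{tr}(A^2\mathsf HA)}{[A]^2}+\operatorname{tr}(\mathsf HA)\right).
$$

By (1.2) and (2.1), for all $\xi$ and $A$,

$$
|\Phi(\xi,A)|\le c,\qquad |\mathcal R(\xi,A)|\le c|A|. \tag{3.5}
$$

**Lemma 3.1.** *Let $v$ be a classical solution and $\zeta\in C^1_c(\mathbb R^n)$. The function $t\mapsto\int\zeta\,\Phi(Dv,D^2v)\,dx$ is Lipschitz, and its derivative is*

$$
\int\Big(\zeta\,\mathcal R(Dv,D^2v)+\Phi(Dv,D^2v)\,\langle DH(Dv),D\zeta\rangle\Big)\,dx.
$$

*Proof.* At time $t_0+s$ the function equals $\int\zeta(X_s)\Phi(p,A_s)J_s\,dy$. By (3.4),

$$
\frac d{ds}\big(\Phi(p,A_s)J_s\big)=\mathcal R(p,A_s)J_s.
$$

We differentiate under the integral sign and change variables back. ∎

The next lemma is the only place where (1.4) is used.

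**Lemma 3.2.** *Under (1.4) there is $\kappa\equiv\kappa(n,H,a,K)\in(0,1]$ such that*

$$
\mathcal R(\xi,A)\le-\kappa|A|+1+c\,|\operatorname{tr}(\mathsf aA)| \tag{3.6}
$$

*for every $\xi\in K$ and every symmetric matrix $A$.*

*Proof.* The matrix $A\mathsf HA$ is symmetric and non-negative, so that

$$
\operatorname{tr}(\mathsf aA\mathsf HA)\ge\nu\operatorname{tr}(A\mathsf HA)=\nu|\mathsf H^{1/2}A|^2.
$$

Suppose that the left-hand side vanishes and $|A|=1$. Then the range of $A$ lies in $\ker\mathsf H$, which has dimension at most one. Hence $A=\pm e\otimes e$ with $|e|=1$, and $|\operatorname{tr}(\mathsf aA)|\ge\nu$.

By compactness and homogeneity we conclude that

$$
\operatorname{tr}(\mathsf aA\mathsf HA)+|A|\,|\operatorname{tr}(\mathsf aA)|\ge\kappa|A|^2
$$

for some $\kappa\in(0,1]$. The second term in the definition of $\mathcal R$ is bounded by $c|\operatorname{tr}(\mathsf aA)|$, and $|A|^2/[A]\ge|A|-1$. This gives (3.6). ∎

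## 4. Basic approximation

Here we use only the elliptic equation, at a fixed time. For the Laplacian the next lemma belongs to the classical theory [11, 1]. Our proof uses a penalization of the type studied by Brezis [9], which is closely related to partial balayage [18]. Decompositions of this kind replace the Calderón–Zygmund one in the work of Ouyang & Spector & Stockdale [24].

**Lemma 4.1.** *Let $g$ be Lipschitz on $B_8$, with $|Dg|\le M$. Assume that $\operatorname{div}a(Dg)$ is a measure of total variation $m-1<\infty$. Then:*

*(i) $Dg$ has an approximate differential $\nabla^2g$ almost everywhere in $B_7$, and*

$$
\int_{B_7}\big|\operatorname{tr}\big(Da(Dg)\nabla^2g\big)\big|\,dx\le m. \tag{4.1}
$$

*(ii) For every $\lambda\ge1$ there is $v_0\in W^{2,\infty}(\mathbb R^n)$ such that*

$$
\|Dv_0\|_\infty+\operatorname{Lip}(Dv_0)\le c_1\lambda,\qquad |B_6\cap\{v_0\ne g\}|\le \frac{c\,m}{\lambda}, \tag{4.2}
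$$

*where $c_1\equiv c_1(n)$.*

*Proof. Step 1: Penalization.* For $\varepsilon>0$, monotone operator theory provides $w_\varepsilon\in g+W^{1,2}_0(B_8)$ solving

$$
\operatorname{div}a(Dw_\varepsilon)=f_\varepsilon:=\lambda T_\varepsilon(w_\varepsilon-g).
$$

Testing with $w_\varepsilon-g$ gives $\|Dw_\varepsilon\|_{L^2}\le c$.

Next we test with $\varphi=T_\delta(w_\varepsilon-g)$. By monotonicity of $a$,

$$
\int f_\varepsilon\varphi\,dx=-\int\langle a(Dw_\varepsilon),D\varphi\rangle\,dx\le-\int\langle a(Dg),D\varphi\rangle\,dx\le m.
$$

The last inequality holds because $\varphi$ is a $W^{1,2}$-limit of test functions bounded by one. Letting $\delta\to0$ we find $\|f_\varepsilon\|_{L^1}\le m$. Consequently

$$
|\{|w_\varepsilon-g|\ge\varepsilon\}|\le m/\lambda,\qquad \|f_\varepsilon\|_{L^2}^2\le\lambda m.
$$

The difference quotient estimate [17, Chapter 8] now gives

$$
\int_{B_7}|D^2w_\varepsilon|^2\,dx\le c\int_{B_8}\big(|f_\varepsilon|^2+|Dw_\varepsilon|^2\big)\,dx\le c\lambda m.
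$$

Along a sequence $\varepsilon\to0$, the functions $w_\varepsilon$ converge weakly in $W^{2,2}(B_7)$, strongly in $W^{1,2}(B_7)$, and almost everywhere. By Fatou's lemma and lower semicontinuity, the limit $w$ satisfies

$$
|B_7\cap\{w\ne g\}|\le\frac m\lambda,\qquad \int_{B_7}|\operatorname{div}a(Dw)|\,dx\le m,\qquad \|Dw\|^2_{W^{1,2}(B_7)}\le c\lambda m. \tag{4.3}
$$

*Step 2: Conclusion.* Almost everywhere on $\{w=g\}$ we have $Dg=Dw$. Hence, almost everywhere on this set, $Dg$ has approximate differential $D^2w$. Take $\lambda=2^j$. By (4.3), almost every point of $B_7$ lies in $\{w=g\}$ for all large $j$. Fatou's lemma then gives (i).

For (ii) we may subtract a constant from both $g$ and $w$, and assume that $w$ has zero mean on $B_7$. We apply Lemma 2.1 to $\chi w$, where $\chi\in C_c^\infty(B_7)$ equals one on $B_6$. Since $\|\chi w\|^2_{W^{2,2}}\le c\lambda m$, estimate (4.2) follows from (4.3). ∎

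## 5. Comparison estimates

No convexity of $H$ is used in this section.

**Proposition 5.1.** *There is $c_0\in(0,1]$, depending only on the data, with the following property. Let $0<\tau\le c_0$, $|t_0|\le4$ and $m(t_0)<\infty$. Then there is a classical solution $v$ on $\{|t-t_0|\le\tau\}$, satisfying (3.1), such that*

$$
|D^2v|\le c/\tau,\qquad |DH(Dv)|\le1/\tau, \tag{5.1}
$$

*and, for every $t$ with $|t-t_0|\le\tau$,*

$$
\big|\{x\in B_4: v(t,x)\ne u(t,x)\}\big|\le c\,\tau\, m(t_0)+c\int_{t_0-\tau}^{t_0+\tau}m(s)\,ds. \tag{5.2}
$$

*Proof. Step 1: Choice of $v$.* Put $\lambda=c_0/\tau\geq1$, and apply Lemma 4.1(ii) to $g=u(t_0,\cdot)$. If $c_0\le1/(2Lc_1)$, then (3.1) holds. Let $v$ be the corresponding classical solution, and set $b=DH(Dv)$. By (3.3) and (4.2),

$$
|Dv|+|D^2v|+|b|+|Db|\le c\lambda. \tag{5.3}
$$

Until $c_0$ is fixed in Step 3, all constants are independent of $c_0$.

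Let $e=v-u$. Both $v$ and $u$ solve the first equation in (1.1), so that almost everywhere

$$
|\partial_te+\langle b,De\rangle|=\big|H(Du)-H(Dv)-\langle DH(Dv),Du-Dv\rangle\big|\le\frac L2|De|^2.
$$

For $k>0$, the Lipschitz function $\psi=|T_k(e)|$ therefore satisfies

$$
|\partial_t\psi+\langle b,D\psi\rangle|\le\frac{L}{2k}\,\mathbf 1_{\{|e|<k\}}|De|^2. \tag{5.4}
$$

*Step 2: Truncation estimate.* Fix a time $t$ with $m(t)<\infty$, and a Lipschitz function $\eta$ supported in $\overline{B_6}$, with $0\le\eta\le1$. By (1.2),

$$
\begin{aligned}
\frac\nu k\int_{\{|e|<k\}}\eta|De|^2\,dx&\le\int\eta\,\langle a(Dv)-a(Du),DT_k(e)\rangle\,dx\\
&=-\int\eta\,T_k(e)\operatorname{div}a(Dv)\,dx-\int\langle a(Du),D(\eta T_k(e))\rangle\,dx\\
&\qquad-\int T_k(e)\,\langle a(Dv)-a(Du),D\eta\rangle\,dx.
\end{aligned}
$$

Since $|\eta T_k(e)|\le1$, the second integral on the right is bounded by $m(t)$. For the other two we use (5.3), and we obtain

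$$
\frac\nu k\int_{\{|e|<k\}}\eta|De|^2\,dx\le m(t)+c\lambda\int\psi\,(\eta+|D\eta|)\,dx. \tag{5.5}
$$

*Step 3: Propagation.* Now let $\eta$ depend also on time. Integrating by parts, and then using (5.3)–(5.5), we find for almost every $t$

$$
\begin{aligned}
\frac d{dt}\int\eta\psi\,dx&=\int\eta\big(\partial_t\psi+\langle b,D\psi\rangle\big)\,dx+\int\psi\big(\partial_t\eta+\operatorname{div}(\eta b)\big)\,dx\\
&\le c\,m(t)+c\lambda\int\eta\psi\,dx+\int\psi\big(\partial_t\eta+c_2\lambda|D\eta|\big)\,dx.
\end{aligned}
$$

The constants do not depend on $k$, and we may assume that $|b|\le c_2\lambda$. We fix

$$
c_0=\min\{1,\ 1/(2Lc_1),\ 1/c_2\},
$$

which gives (5.1).

Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,5]$ and $\chi=0$ on $[6,\infty)$. For $t_0\le t\le t_0+\tau$ we choose

$$
\eta(t,x)=\chi\big(|x|+c_2\lambda(t-t_0)\big).
$$

Then $\partial_t\eta+c_2\lambda|D\eta|=0$, and $\eta=1$ on $B_4$. Since $\lambda\tau\le1$, Gronwall's lemma yields

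$$
\int_{B_4}\psi(t,x)\,dx\le c\,|B_6\cap\{v_0\ne u(t_0,\cdot)\}|+c\int_{t_0}^{t_0+\tau}m(s)\,ds.
$$

As $k\to0$, the function $\psi$ increases to $\mathbf 1_{\{v\ne u\}}$. Together with (4.2), this proves (5.2) for $t\ge t_0$. Inequality (5.4) is two-sided, so the same argument applies backwards in time. ∎

We shall apply the proposition along a grid. For $\tau\le c_0$ and $\theta\in(0,\tau)$, consider the times $t_j=\theta+j\tau$ that lie in $[-3,3]$. By averaging in $\theta$ and using (2.2), we can choose $\theta$ so that $\sum_j\tau m(t_j)\le\mathfrak m$. Let $v_j$ be the classical solution associated with $t_j$, and put

$$
\varepsilon_j=\tau m(t_j)+\int_{t_j-\tau}^{t_j+\tau}m(s)\,ds.
$$

Then

$$
\sup_{|t-t_j|\le\tau}\big|B_4\cap\{v_j(t,\cdot)\ne u(t,\cdot)\}\big|\le c\,\varepsilon_j,\qquad \sum_j\varepsilon_j\le3\mathfrak m. \tag{5.6}
$$

## 6. The BV estimate

*Proof of Theorem 1.1. Step 1: One time interval.* Fix $\zeta\in C^1_c(B_2)$, with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$. With the grid just constructed, set

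$$
P_j(t)=\int\zeta\,\Phi(Dv_j,D^2v_j)\,dx,\qquad P(t)=\int\zeta\,\Phi(Du,\nabla^2u)\,dx.
$$

By Lemma 4.1(i), $P(t)$ is defined whenever $m(t)<\infty$, and in particular at the grid times. By (3.5), $|P(t)|\le c$.

At such a time, $Dv_j=Du$ and $D^2v_j=\nabla^2u$ almost everywhere on $B_4\cap\{v_j=u\}$. Hence (3.5) and (5.6) give

$$
|P_j(t_j)-P(t_j)|+|P_j(t_{j+1})-P(t_{j+1})|\le c\,\varepsilon_j. \tag{6.1}
$$

We compute $P_j'(t)$ by Lemma 3.1 and split the integral into two parts.

- On $\{v_j=u\}$ we have $Dv_j\in K$, and we use (3.6) and (4.1).
- On $\{v_j\ne u\}$ both the integrand and $|D^2v_j|$ are bounded by $c/\tau$, by (3.5) and (5.1).

For almost every $t\in(t_j,t_{j+1})$ we obtain

$$
P_j'(t)\le-\kappa\int\zeta|D^2v_j|\,dx+c\,m(t)+\frac{c\,\varepsilon_j}\tau.
$$

We integrate in time and use (6.1):

$$
\kappa\int_{t_j}^{t_{j+1}}\!\!\int\zeta|D^2v_j|\,dx\,dt\le P(t_j)-P(t_{j+1})+c\,\varepsilon_j. \tag{6.2}
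$$

*Step 2: Summation.* The terms $P(t_j)-P(t_{j+1})$ telescope. Since $P$ is bounded, (5.6) and (6.2) give

$$
\sum_j\int_{t_j}^{t_{j+1}}\!\!\int_{B_1}|D^2v_j|\,dx\,dt\le c\,\mathfrak m, \tag{6.3}
$$

with $c$ independent of $\tau$.

Let $\pi$ be the nearest point projection onto $\overline{B_M}$. Define $V_\tau=\pi(Dv_j)$ for $t_j\le t<t_{j+1}$; these intervals cover $(-1,1)$. By (6.3) and (5.6),

$$
\int_{Q_1}|DV_\tau|\,dz\le c\,\mathfrak m,\qquad \int_{Q_1}|V_\tau-Du|\,dz\le c\,\tau\,\mathfrak m.
$$

The same bounds hold with $H(V_\tau)$ and $H(Du)$ in place of $V_\tau$ and $Du$. Letting $\tau\to0$, we see that the spatial derivatives of $Du$ and of $H(Du)$ are measures in $Q_1$, of mass at most $c\,\mathfrak m$. Finally,

$$
\partial_tDu=-D\big(H(Du)\big) \tag{6.4}
$$

in the sense of distributions. This proves (1.5) for $R=1$, and the general case follows by scaling. ∎

## 7. The non-degenerate case

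We now assume that $D^2H>0$, and take $K=\overline{B_M}$. Instead of cutting $H$ off, we modify it outside a neighborhood of $K$ so that $\nu_0I\le D^2H$ and (2.1) hold on $\mathbb R^n$, for some $\nu_0>0$. This is done by adding to the cut-off Hamiltonian a large multiple of a convex function that vanishes near $K$ and grows quadratically. The Legendre transform then satisfies $D^2H^*\le\nu_0^{-1}I$.

The decomposition into segments used below is standard in optimal transport [10]. Its relation to the Laplacian of distance functions is studied in [12].

### 7.1. Calibrated segments

For every $b\in\mathbb R^n$ we have $\partial_tu+\langle b,Du\rangle\le H^*(b)$ almost everywhere. By mollification,

$$
u(t,x)-u(s,y)\le(t-s)\,H^*\Big(\frac{x-y}{t-s}\Big) \tag{7.1}
$$

for $(s,y),(t,x)\in Q_8$ with $s<t$. We call the segment joining these points *calibrated* if equality holds. Equality then holds on all its subsegments.

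Let $(t,x)$ be the midpoint of a calibrated segment of duration $2\tau$ and velocity $b$, and put $p=DH^*(b)$. Applying (7.1) between $(t,y)$ and each of the two endpoints gives

$$
|u(t,y)-u(t,x)-\langle p,y-x\rangle|\le\frac{|y-x|^2}{2\nu_0\tau}\qquad\text{for }y\in B_8. \tag{7.2}
$$

Thus $Du(t,x)=p$ and $b=DH(p)$. In particular $|b|\le c$, and the relative interior of a calibrated segment is a characteristic.

Put $U=Q_1$. Let $G_\tau$ be the set of points of $U$ that are midpoints of a calibrated segment of duration $2\tau$ contained in $\overline U$. This set is relatively closed in $U$. We claim that

$$
|Du(t,x)-Du(t,x')|\le\frac c\tau|x-x'|\qquad\text{for }(t,x),(t,x')\in G_\tau. \tag{7.3}
$$

To see this, let $y$ be any point with $|y-x'|=|x-x'|$, and combine (7.2) for the three pairs $(x,x')$, $(x,y)$ and $(x',y)$.

**Lemma 7.1.** *For every $\tau>0$ we have $|U\setminus G_\tau|\le c\,\tau\,\mathfrak m$.*

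*Proof.* We may assume that $2\tau\le c_0$, and we use (5.6) with $2\tau$ in place of $\tau$. Fix $t\in(-1,1)$, and choose $j$ with $|t-t_j|\le\tau$. For $x\in B_1$ put

$$
x_\pm=x\pm\tau DH(Dv_j(t,x)).
$$

These points lie in $B_4$ by (5.1). The maps $x\mapsto x_\pm$ have the form $X_{s\pm\tau}\circ X_s^{-1}$, so they are bi-Lipschitz with constant $3$. By (5.6), for all $x\in B_1$ outside a set of measure $c\,\varepsilon_j$, we have $u=v_j$ at both points $(t\pm\tau,x_\pm)$.

By (3.2), the function $v_j$ satisfies (7.1) with equality between these two points. Hence so does $u$, and the segment is calibrated. Its velocity is then bounded by $c$, so it lies in $\overline U$ unless $(t,x)$ is within distance $c\tau$ of $\partial U$. Integration in $t$ concludes the proof. ∎

### 7.2. The measure carried by the endpoints

By Theorem 1.1, $Du\in BV(U)$. We denote by $\nabla^2u\in L^1(U)$ the density of the absolutely continuous part of its spatial derivative.

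The set $G=\bigcup_{\tau>0}G_\tau$ has full measure in $U$. Each $z\in G$ is interior to a unique maximal calibrated segment in $\overline U$, whose time interval we denote by $[\alpha(z),\beta(z)]$. The relative interiors of these segments form a partition of $G$. The functions $\alpha$ and $\beta$ are semicontinuous on each $G_\tau$, and hence Borel.

Enumerate the rational times, and label each segment by its position at the first rational time in this enumeration that is interior to it. By (7.3), each of the resulting cross-sections is a countable union of sets on which $Du$ is Lipschitz. A Lipschitz map agrees with a $C^1$ map outside a set of arbitrarily small measure. After discarding null sets of labels, we thus obtain countably many times $s_i$, Borel sets $S_i\subset\mathbb R^n$ of labels, and maps $p_i\in C^1(\mathbb R^n,\mathbb R^n)$ such that

$$
Du(s_i,y)=p_i(y)\qquad\text{for }y\in S_i.
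$$

By (7.3) again, the discarded segments cover a null subset of $U$. Put

$$
Y_i(t,y)=y+(t-s_i)DH(p_i(y)),\qquad \Psi_i=(t,Y_i),\qquad J_i=\det D_yY_i.
$$

We write $\alpha,\beta$ for $\alpha(s_i,y),\beta(s_i,y)$. The area formula gives

$$
\int_Uf\,dz=\sum_i\int_{S_i}\int_\alpha^\beta f(\Psi_i)\,|J_i|\,dt\,dy \tag{7.4}
$$

for every Borel function $f\ge0$. We define a measure $\gamma$ on $\overline U$ by

$$
\int f\,d\gamma=\sum_i\int_{S_i}\ \sum_{t\in\{\alpha,\beta\}}f(\Psi_i(t,y))\,|J_i(t,y)|\,dy. \tag{7.5}
$$

**Lemma 7.2.** *The measure $\gamma$ is finite, and for every $\eta\in C(\overline U)$*

$$
\lim_{\tau\to0}\frac1\tau\int_{U\setminus G_\tau}\eta\,dz=\int\eta\,d\gamma.
$$

*Proof.* For $\alpha<t<\beta$, the point $\Psi_i(t,y)$ lies outside $G_\tau$ exactly when $t$ belongs to

$$
I_\tau=\{t\in(\alpha,\beta):\ \min\{t-\alpha,\beta-t\}<\tau\}.
$$

For fixed $i$ and $y$, as $\tau\to0$,

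$$
\frac1\tau\int_{I_\tau}\eta(\Psi_i)|J_i|\,dt\longrightarrow\sum_{t\in\{\alpha,\beta\}}\eta(\Psi_i)|J_i|. \tag{7.6}
$$

Taking $\eta=1$, we deduce from (7.4), Fatou's lemma and Lemma 7.1 that $\gamma(\overline U)\le c\,\mathfrak m$.

The left-hand side of (7.6) is bounded by $2\|\eta\|_\infty\max_{[\alpha,\beta]}|J_i|$. It remains to show that this bound is integrable.

The function $J_i(\cdot,y)$ is a non-zero polynomial. Near any point where it does not vanish, $\Psi_i$ is a $C^1$ diffeomorphism. Since $Du(\Psi_i(t,y))=p_i(y)$ for $y\in S_i$ and $\alpha<t<\beta$, locality of approximate differentials gives

$$
\nabla^2u(\Psi_i)\,D_yY_i=Dp_i
$$

for almost every such $(t,y)$. By Jacobi's formula,

$$
\partial_tJ_i=\operatorname{tr}\big(D^2H(p_i)\nabla^2u(\Psi_i)\big)J_i.
$$

Therefore, by (7.4),

$$
\sum_i\int_{S_i}\max_{[\alpha,\beta]}|J_i|\,dy\le\gamma(\overline U)+c\int_U|\nabla^2u|\,dz<\infty.
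$$

The lemma follows by dominated convergence. ∎

### 7.3. Proofs of the results

*Proof of Theorem 1.3.* Part (iii) is Lemma 7.1 after scaling.

*Step 1: The singular part is controlled by $\gamma$.* Fix $t$ and $\tau$. By (7.3), we can extend $Du(t,\cdot)$ from the slice of $G_\tau$ to a map $g$ on $\mathbb R^n$, with $|g|\le M$ and $\operatorname{Lip}g\le c/\tau$. For almost every $t$ we have $Dg=\nabla^2u$ almost everywhere on that slice.

Let $\varphi\in C^1_c(U,\mathbb R^{n\times n})$. In each slice we write $Du=g+(Du-g)$ and integrate the first term by parts. Integrating the resulting bound in time, we find

$$
\Big|\int_U\langle Du,\operatorname{div}\varphi\rangle\,dz\Big|\le\int_U|\varphi||\nabla^2u|\,dz+\frac c\tau\int_{U\setminus G_\tau}|\varphi|\,dz+c\|D\varphi\|_\infty|U\setminus G_\tau|.
$$

We let $\tau\to0$ and use Lemmas 7.1 and 7.2. It follows that

$$
|D^sDu|\le c\,\gamma\qquad\text{in }U. \tag{7.7}
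$$

*Step 2: The Cantor part is singular with respect to $\gamma$.* For each $i$, cover the open set $\{J_i\ne0\}$ by countably many balls $O$ such that $\Psi_i$ is a diffeomorphism near $\overline O$. On $\Psi_i(O)$ define the $C^1$ map $g_{i,O}$ by

$$
g_{i,O}(\Psi_i(t,y))=p_i(y).
$$

Let $S$ be the approximate discontinuity set of $Du$ in $U$, and set

$$
Z=S\cup\bigcup_{i,O}\big\{z\in (U\cap\Psi_i(O))\setminus S:\ \widetilde{Du}(z)=g_{i,O}(z)\big\}.
$$

By Lemma 2.2, applied to $Du$ and to the maps $Du-g_{i,O}$, the Cantor part of $D_zDu$ vanishes on $Z$.

We claim that $\gamma(U\setminus Z)=0$. By (7.5), it suffices to consider an endpoint $z=\Psi_i(t,y)\in U\setminus S$ with $y\in S_i$ and $J_i(t,y)\ne0$, and to show that $z\in Z$.

Put $q=\widetilde{Du}(z)$. The point $z$ is a Lebesgue point of $D_zu=(-H(Du),Du)$. Hence the Lipschitz function $u$ is differentiable at $z$, with gradient $(-H(q),q)$. We differentiate along the calibrated segment that ends at $z$, whose velocity is $b=DH(p_i(y))$, and obtain

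$$
\langle b,q\rangle-H(q)=H^*(b).
$$

This forces $q=p_i(y)$. Thus $z\in Z$, and the claim is proved.

By (7.7), the spatial derivatives of $Du$ have no Cantor part in $U$. By (6.4) and the chain rule, neither does $\partial_tDu$. This proves (i).

*Step 3: The jump part.* Let $(\mathbf n_t,\mathbf n_x)$ be the unit normal to the jump set $J$ of $Du$. Since $D_zu$ is a gradient, its jump is parallel to this normal. Therefore $Du^+-Du^-=\vartheta\,\mathbf n_x$ for a scalar function $\vartheta$. By (i) and the chain rule,

$$
D^sDu=\vartheta\,\mathbf n_x\otimes\mathbf n_x\ \mathcal H^n\llcorner J,\qquad \mu^s=\langle a(Du^+)-a(Du^-),\mathbf n_x\rangle\ \mathcal H^n\llcorner J.
$$

The inequalities in (ii) now follow from (1.2). If $\mu^s=0$, then $D^2u\in L^1_{\rm loc}$. The remaining second derivatives are recovered from (6.4) and from $\partial_tu=-H(Du)$. ∎

*Proof of Corollary 1.4.* The implications (d) ⇒ (c) ⇒ (a) ⇒ (b) are immediate. If (b) holds, then $u$, regarded as a function of $(t,x)$, solves (1.1) with datum $dt\otimes\operatorname{div}a(Du)$. Theorem 1.3 gives (d). The estimate is (1.5) for $H(\xi)=|\xi|^2-1$ and $a(\xi)=\xi$, divided by $2R$. ∎

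## 8. Sharpness, extensions

### 8.1. Proof of Theorem 1.2

Sufficiency follows from Theorem 1.1, applied locally. For necessity, assume that $\ker D^2H(\xi_0)$ contains a two-dimensional plane. Let $x'$ denote the orthogonal projection of $x$ onto that plane. We put

$$
b_0=DH(\xi_0),\qquad \ell(t,x)=\langle\xi_0,x\rangle-tH(\xi_0).
$$

On functions of $x'$, the operator $\mathcal Lf=\operatorname{tr}(Da(\xi_0)D^2f)$ is elliptic with constant coefficients. The Hessian of its fundamental solution is not locally integrable. By mollifying and cutting off that solution, we find smooth functions $f_k\neq0$, compactly supported in the unit square, such that

$$
\int|\mathcal Lf_k|\,dx'\le4^{-k},\qquad\int|D^2f_k|\,dx'=1.
$$

We extend them periodically. Choose pairwise disjoint balls $B^k\subset B_1$, and functions $0\le\chi_k\in C_c^\infty(B^k)$ with $\int\chi_k\,dx=1$. For fixed $k$ let

$$
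h(x)=\varepsilon^2\chi_k(x)f_k(x'/\varepsilon).
$$

As $\varepsilon\to0$ we have, uniformly in $x$,

$$
Dh\to0,\qquad D^2h-\chi_k\,(D^2f_k)(x'/\varepsilon)\to0,\qquad D^2H(\xi_0+Dh)\,D^2h\to0.
$$

The last assertion holds because the range of $D^2f_k$ lies in $\ker D^2H(\xi_0)$.

For small $\varepsilon$, condition (3.1) therefore holds with $\tau=1$ and $v_0=\ell(0,\cdot)+h$. Let $u_k$ be the corresponding classical solution. Outside the support of $\chi_k$ the map $X_t$ is the translation by $tb_0$. Hence $u_k(t,\cdot)-\ell(t,\cdot)$ is supported in $B^k+tb_0$. Moreover, $DX_t\to I$ uniformly, and

$$
D^2u_k(t,X_t)=D^2h\,(DX_t)^{-1}.
$$

We can thus fix $\varepsilon=\varepsilon_k$ so small that, for all $|t|\le1$,

$$
|Du_k-\xi_0|\le2^{-k},\qquad \int|D^2u_k|\,dx\ge\frac12,\qquad \int|\operatorname{div}a(Du_k)|\,dx\le2\cdot4^{-k}.
$$

Set $u=\ell+\sum_k(u_k-\ell)$. The series converges in $C^1$, and its terms have disjoint supports. Hence $u$ solves the first equation in (1.1) everywhere in $(-1,1)\times\mathbb R^n$, and

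$$
\operatorname{div}a(Du)=\sum_k\operatorname{div}a(Du_k)\in L^1.
$$

On the other hand, the supports of the terms lie in a bounded set. Each term contributes at least $1/2$ to the variation of $Du$ in $\{|t|<1/2\}$. Therefore $Du\notin BV_{\rm loc}$. ∎

### 8.2. Sharpness of Theorem 1.3

Positive definiteness cannot be replaced by (1.4). Take $H(\xi)=\xi_1^2+\dots+\xi_{n-1}^2$, and let $u=u(x_n)$ be a primitive of the Cantor function. Then $u$ solves (1.1) with $a(\xi)=\xi$, and $D^2u$ is a non-zero Cantor measure.

### 8.3. The additive term in (1.5)

The term $R^n$ cannot be dropped when $n\geq2$. Take $H(\xi)=|\xi|^2/2$ and $A=\delta\operatorname{diag}(1,-1,0,\dots,0)$, with $\delta$ small. The function

$$
u(t,x)=\tfrac12\langle A(I+tA)^{-1}x,x\rangle
$$

solves the first equation in (1.1) in $Q_8$. It satisfies $|D^2u|\approx\delta$, while $|\Delta u|\le c\delta^2$. In particular, the comparison of measures in Theorem 1.3(ii) does not extend to the absolutely continuous parts.

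### 8.4. Other operators

The one-dimensional kernel allowed in (1.4) lets us treat space-time operators as well. Suppose that $D^2H>0$, that $u$ solves the first equation in (1.1), and that $\partial_t^2u+\Delta u$ is a measure. Then $u$ is a stationary solution in $\mathbb R^{n+1}$ for the Hamiltonian $(q,\xi)\mapsto q+H(\xi)$, whose Hessian has rank $n$. Theorem 1.1 gives $D_zu\in BV_{\rm loc}$.

Only the values of $a$ on $K$ enter (1.1). If $0\notin K$ and $p>1$, the field $|\xi|^{p-2}\xi$ agrees on $K$ with a radial field satisfying (1.2). In that case Theorem 1.1 applies to the $p$-Laplacian.

Proposition 5.1 holds for every $H\in C^2$. We do not know for which Hamiltonians with indefinite Hessian the conclusion of Theorem 1.1 remains true.
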